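\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Hpp}{H^{++}_\Gamma}
\newcommand{\cH}{\mathcal H^{++}_\Gamma}
\newcommand{\cD}{\mathcal D_\Gamma}
\newcommand{\cA}{\mathcal A_\Gamma}
\newcommand{\cK}{\mathcal K}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\bu}{\mathbf u}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{repmain}{Theorem \ref{main}}
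\numberwithin{equation}{section}

\title{Density of Anosov representations among metric potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Anosov representations of a non-elementary cubulated hyperbolic group are dense in its space of metric potentials, equipped with the extended Thurston metric. More precisely, the stable length of any proper potential agrees with the logarithmic spectral radius of a projective Anosov representation into some $\SL_m(\Z)$, on all group elements at once and up to a factor arbitrarily close to $1$. We also approximate any finite list of potentials, up to scale, by the first simple root lengths of a single representation. As a consequence, the marked length spectrum of every closed negatively curved manifold of dimension two or three is a uniform limit of marked length spectra of convex cocompact real projective manifolds.
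\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a non-elementary Gromov hyperbolic group. Negatively curved metrics, generating sets, cubulations and random walks all produce left-invariant hyperbolic pseudo-metrics on $\Gamma$. The \emph{space of metric structures} $\cD$ collects these up to rough similarity \cite{Fur02,OR23}. Dropping symmetry leads to the larger \emph{space of metric potentials} $\cH$ of Cantrell, Reyes and Sert \cite{CRS24}. A proper potential $\psi$ has a stable length function $\ell_\psi$ and an entropy $h(\psi)$. Jyothis and Mart\'inez-Granado \cite{JMG26} extended Thurston's asymmetric metric \cite{Thu98} to $\cH$ by the formula
\begin{equation}\label{eq:d}
d(\psi,\psi')=\log\sup_{g}\frac{h(\psi')\,\ell_{\psi'}(g)}{h(\psi)\,\ell_\psi(g)},
\end{equation}
where $g$ runs over the elements of infinite order. They also showed that an Anosov representation, together with an admissible linear functional, defines a potential, and that $d$ restricts to the metrics of Carvajales, Dai, Pozzetti and Wienhard \cite{CDPW24}. Write $\cA$ for the set of points defined by spectral radii of projective Anosov representations of all dimensions. We then have inclusions
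\[
\cA\subset\cH\supset\cD .
\]

This paper addresses the converse problem: how much of $\cH$ can be seen by linear representations? A potential is subject only to coarse inequalities. Anosov representations come in countably many finite-dimensional families, and their eigenvalues satisfy algebraic relations. We prove that $\cA$ is nevertheless dense whenever $\Gamma$ is \emph{cubulated}, that is, acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex. This class contains free groups, surface groups, fundamental groups of closed hyperbolic $3$-manifolds \cite{KM12,BW12}, and finitely presented $C'(1/6)$ groups \cite{Wis04}.

We now describe the results in more detail.

\subsection{Approximating potentials by representations}

For an invertible matrix, let $\lambda_1\ge\lambda_2\ge\cdots$ be the logarithms of the moduli of its eigenvalues. Let $\Hpp$ be the set of proper potentials, before passing to rough similarity classes.

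\subsubsection{The spectral radius}
Our main result requires no rescaling of the potential.

\begin{theorem}\label{main}
Let $\Gamma$ be a non-elementary cubulated hyperbolic group, let $\psi\in\Hpp$ and let $\eps>0$. There are $m\ge 2$ and a projective Anosov representation $\rho\colon\Gamma\to\SL_m(\Z)$ such that
\[
\ell_\psi(g)\le\lambda_1(\rho(g))\le(1+\eps)\,\ell_\psi(g)\qquad\text{for all }g\in\Gamma .
\]
If $\psi$ is symmetric, then $\rho$ can be chosen to preserve a non-degenerate integral quadratic form.
\end{theorem}

\begin{corollary}\label{dense}
For such $\Gamma$, the set $\cA$ is dense in $\cH$, and $\cA\cap\cD$ is dense in $\cD$, for the metric $d_{\mathrm{sym}}(x,y)=d(x,y)+d(y,x)$.
\end{corollary}

Thus, for these groups, the Thurston metric on potentials is determined by its restriction to representations. Any inequality that holds for the length spectra of all Anosov representations, and is closed under uniform limits, holds for all proper potentials.

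\subsubsection{Simple roots}
The simple root lengths are just as flexible, and they can be chosen independently of one another.

\begin{theorem}\label{roots}
Let $\Gamma$ be as above, let $\psi_0,\dots,\psi_k\in\Hpp$ with $k\ge1$, and let $0<\eps<1$. There are $t_1,\dots,t_k>0$ and a representation $\rho\colon\Gamma\to\SL_m(\Z)$, which is $P_i$-Anosov for $1\le i\le k$, such that
\[
\ell_{\psi_0}\le\lambda_1\circ\rho\le(1+\eps)\,\ell_{\psi_0},\qquad
(1-\eps)\,t_i\ell_{\psi_i}\le(\lambda_i-\lambda_{i+1})\circ\rho\le t_i\ell_{\psi_i}\quad(1\le i\le k).
\]
\end{theorem}

\subsection{Negatively curved manifolds}

If $Y$ is a closed negatively curved Riemannian manifold and $g\in\pi_1(Y)$ is non-trivial, let $c_g$ be the corresponding oriented closed geodesic, viewed as an orbit in $T^1Y$.

\begin{corollary}\label{manifolds}
Suppose that $\Gamma=\pi_1(Y)$ is cubulated, which is automatic if $\dim Y\in\{2,3\}$. Let $\eps>0$.
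\begin{enumerate}
\item There is a convex cocompact, strictly convex real projective manifold with fundamental group $\Gamma$ in which every $g\ne1$ has Hilbert length between $\operatorname{length}(c_g)$ and $(1+\eps)\operatorname{length}(c_g)$.
\item For every continuous $f\colon T^1Y\to[0,\infty)$ there is a projective Anosov representation $\rho\colon\Gamma\to\SL_m(\Z)$ such that
\[
\Big|\lambda_1(\rho(g))-\int_{c_g}f\,\Big|\le\eps\operatorname{length}(c_g)\qquad\text{for all }g\neq1 .
\]
\end{enumerate}
\end{corollary}

\subsection{Relation to earlier work}

The closest result is the theorem of Douba, Fl\'echelles, Weisman and Zhu \cite{DFWZ25} that every cubulated hyperbolic group admits a projective Anosov representation. They use the work of Agol \cite{Ago13} and Haglund--Wise \cite{HW08} to embed a finite index subgroup in a right-angled Coxeter group, and they restrict a generic reflection representation in the sense of Vinberg \cite{Vin71}. We take from these papers the idea of attaching a reflection to each hyperplane of a finite cover. What is new is a choice of Cartan matrix that encodes a given potential, and an estimate of the resulting products which is sharp enough to recover it. The same estimate gives the Anosov property, so we also obtain another proof of their existence theorem.

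Two other families are known to be dense in $\cD$: word metrics, by Reyes \cite{OR23}, and Green metrics, by Cantrell, Mart\'inez-Granado and Reyes \cite{CMGR26}. Both are built from auxiliary data on the group which do not have to respect its relations. Brody and Reyes \cite{BR24} approximate certain real hyperbolic lattice actions by cubulations. We know of no earlier density theorem for Anosov representations in $\cD$ or $\cH$, even for free groups or surface groups.

For a closed surface group, Hitchin representations would not suffice. Their Hilbert lengths come from filling geodesic currents \cite{MZ19}, and the projective filling currents form a closed proper subset of $\cD$ \cite{Sap24,FF22}.

\subsection{Notational convention}

We fix a word metric on $\Gamma$, with word length $|g|$, stable word length $|g|_\infty$ and Gromov product $(x|y)_z$. Singular values are written $\sigma_1\ge\sigma_2\ge\cdots$. Bold letters $\bu,\bx,\by,\bz$ denote solutions of the recurrence in Section~\ref{sec:cone}. The letter $\eps$ is the error in the final statements, and $\delta$ is a small parameter in the construction.

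\begin{remark}\label{superrigid}
It is not enough to assume that $\Gamma$ is hyperbolic and has an Anosov representation. Let $\Gamma$ be a uniform lattice in $\mathsf{Sp}(n,1)$ with $n\ge2$. By superrigidity \cite{Cor92,GS92} (see also \cite{FH12}), every finite-dimensional real representation of $\Gamma$ is virtually the product of a continuous representation of $\mathsf{Sp}(n,1)$ and a bounded representation commuting with it. Its logarithmic spectral radius is then a multiple of translation length in quaternionic hyperbolic space. So $\cA$ is a single point, whereas $\cD$ is unbounded \cite{OR23}.
\end{remark}

\subsection{Outline of the paper and key ideas}

\begin{enumerate}
\item[\S2] We recall what is needed about potentials, Anosov representations and cube complexes.
\item[\S3] We define the potential $\psi(H,H')$ between two hyperplanes. Along a geodesic, $e^{\psi(H,H')}$ is comparable, up to a bounded additive error, to a function of $H$ times a function of $H'$.
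\item[\S4] We build a reflection representation whose Cartan matrix has off-diagonal entries $-\lfloor\delta e^{\psi(H,H')}\rfloor$, cut off at a large distance. Multiplying reflections along a geodesic amounts to solving a scalar linear recurrence.
\item[\S5] After division by $e^\psi$, this recurrence is a small perturbation of a positive one whose solutions grow at a rate comparable to $\delta$. This growth is slow enough to leave the length spectrum almost unchanged. It is also fast enough to absorb the errors caused by the cutoff and by passing to a finite cover. An invariant cone makes this precise and gives a singular value gap.
\item[\S6] We prove Theorem~\ref{main}, Corollary~\ref{dense} and Theorem~\ref{roots}.
\item[\S7] We apply the results to Hilbert geometries and negatively curved manifolds.
\item[\S8] We list some open questions.
\end{enumerate}

\section{Background}

This section has three parts, on potentials, on Anosov representations and on cube complexes.

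\subsection{Metric potentials}

Following \cite{CRS24}, a \emph{hyperbolic metric potential} is a left-invariant function $\psi\colon\Gamma\times\Gamma\to\R$ such that, for some constant $C$,
\begin{equation}\label{eq:pot}
|\psi(x,z)+\psi(z,y)-\psi(x,y)|\le C\,(x|y)_z+C\qquad\text{for all }x,y,z\in\Gamma .
\end{equation}
Potentials form a vector space. The \emph{stable length} is $\ell_\psi(g)=\lim_n\psi(1,g^n)/n$. The potential is \emph{proper} if $\ell_\psi\ge c\,|\cdot|_\infty$ for some $c>0$. In that case its \emph{entropy} $h(\psi)$ is the exponential growth rate of the number of conjugacy classes with $\ell_\psi\le t$.

The space $\cH$ is the quotient of $\Hpp$ by rough similarity, that is, by positive scaling and bounded errors. Let $D_\Gamma$ be the set of left-invariant hyperbolic pseudo-metrics quasi-isometric to the word metric. It is contained in $\Hpp$, and its image in $\cH$ is $\cD$.

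\begin{lemma}\label{basic}
Let $\psi\in\Hpp$.
\begin{enumerate}
\item If $(x|y)_z$ is bounded, then $\psi(x,y)=\psi(x,z)+\psi(z,y)+O(1)$.
\item Moving $x$ or $y$ a distance $r$ changes $\psi(x,y)$ by $O(r)$.
\item There is $c>0$ such that $\psi(x,y)\ge c\,|x^{-1}y|-O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \eqref{eq:pot}, and (2) follows by taking $z$ adjacent to $x$ or to $y$. For (3) we use a standard consequence of non-elementarity. There is a finite set $F\subset\Gamma$ such that for every $g$, some $k\in gF$ has $(k^{-m}|k^n)_1$ uniformly bounded for all $m,n\ge0$. By (1), we have $\psi(1,k)=\ell_\psi(k)+O(1)$, and likewise $|k|=|k|_\infty+O(1)$. Properness and (2) now give the claim.
\end{proof}

In particular, the stable length of a proper potential is bounded above and below by positive multiples of $|\cdot|_\infty$.

\subsection{Anosov representations}

A representation $\rho\colon\Gamma\to\GL_m(\R)$ is \emph{$P_i$-Anosov} if there are $C,c>0$ with
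\[
\frac{\sigma_{i+1}(\rho(g))}{\sigma_i(\rho(g))}\le Ce^{-c|g|}\qquad\text{for all }g\in\Gamma .
\]
By \cite{KLP18,BPS19}, this agrees with the original definition \cite{Lab06,GW12}. \emph{Projective Anosov} means $P_1$-Anosov. We will use the following criterion.

\begin{theorem}[Kassel--Potrie \cite{KP22}]\label{KP}
A representation $\rho$ of the hyperbolic group $\Gamma$ is $P_i$-Anosov if and only if $(\lambda_i-\lambda_{i+1})\circ\rho\ge c\,|\cdot|_\infty$ for some $c>0$.
\end{theorem}

If $\rho\colon\Gamma\to\SL_m(\R)$ is projective Anosov, then $\psi_\rho(x,y)=\log\sigma_1(\rho(x^{-1}y))$ is a proper potential with stable length $\lambda_1\circ\rho$; see \cite[Theorem~1.3]{JMG26}. The set $\cA$ consists of the classes of these potentials. The symmetrization of $\psi_\rho$ lies in $D_\Gamma$ \cite{CR25}. If $\rho$ preserves a non-degenerate quadratic form, then $\psi_\rho$ is within bounded distance of its symmetrization, so its class lies in $\cD$.

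\subsection{Cube complexes}

From now on $\Gamma$ acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex $X$. We use the path metric $d_X$ of the $1$-skeleton, which is a hyperbolic graph of bounded valence. Geodesics are edge paths. A geodesic crosses each hyperplane at most once.

For a hyperplane $H$, let $N(H)$ be the set of endpoints of edges dual to $H$. This set is convex. The stabilizer $\Stab(H)$ acts cocompactly on it, and so is quasiconvex. We put $d_X(H,H')=d_X(N(H),N(H'))$.

\begin{theorem}[\cite{Ago13,HW08,Min06}]\label{separable}
If $A$ and $B$ are quasiconvex subgroups of a cubulated hyperbolic group $\Gamma$, then every double coset $AgB$ is closed in the profinite topology of $\Gamma$.
\end{theorem}

Here Agol and Haglund--Wise give separability of quasiconvex subgroups, and Minasyan deduces separability of their products.

\section{The potential between two hyperplanes}\label{sec:hyperplanes}

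Fix $\psi\in\Hpp$. We first move it to the vertex set of $X$. Choose a finite set $F$ of vertices meeting every orbit, and define
\[
\psi(x,y)=\min\{\psi(g,k): x\in gF,\ y\in kF\}.
\]
This function is $\Gamma$-invariant, and it is symmetric if the original one is. For a base vertex $o$, it satisfies $\psi(go,ko)=\psi(g,k)+O(1)$. By the Morse lemma, Lemma~\ref{basic} holds for it in the metric $d_X$, with $O(r+1)$ in part (2). In particular it is bounded below, and we may set
\[
\psi(H,H')=\inf\{\psi(x,y):x\in N(H),\ y\in N(H')\}.
\]

Given a geodesic $x_0,\dots,x_N$, let $H_j$ be the hyperplane dual to the edge $[x_{j-1},x_j]$, and put
\[
\Phi_j=\psi(x_0,x_j)-\psi(x_0,x_0).
\]
A hyperplane may run alongside the geodesic for a long time. In the next lemma, $p_j$ and $q_j$ measure how far $H_j$ does so in the forward and backward directions.

\begin{lemma}\label{factor}
There is an integer $C\ge2$, depending only on $X$ and $\psi$, with the following property. For every geodesic $x_0,\dots,x_N$ there are numbers $p_j,q_j\in(0,1]$ and $\theta_{kj}\in[1/C,C]$ such that:
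\begin{enumerate}
\item[(a)] $C^{-1}e^{(j-k)/C}\le e^{\Phi_j-\Phi_k}\le e^{C(j-k)}$ for $0\le k\le j\le N$;
\item[(b)] $\big|e^{\psi(H_k,H_j)}-\theta_{kj}\,p_kq_j\,e^{\Phi_j-\Phi_k}\big|\le C$ for $1\le k<j\le N$;
\item[(c)] any $C$ consecutive indices in $\{1,\dots,N\}$ include some $j$ with $p_jq_j\ge1/C$.
\end{enumerate}
\end{lemma}

\begin{proof}
All implied constants depend only on $X$ and $\psi$. For $k\le j$ we have $\Phi_j-\Phi_k=\psi(x_k,x_j)+O(1)$, so (a) follows from Lemma~\ref{basic}.

Let $j^-$ and $j^+$ be the least and greatest indices $i$ such that $x_i$ is a nearest point of the geodesic to some vertex of $N(H_j)$. Then $j^-\le j\le j^+$. Suppose that $x\in N(H_j)$ has nearest point $x_i$. By hyperbolicity, the segment between $x_i$ and $x_j$ lies in a bounded neighborhood of a geodesic from $x$ to $x_j$. The latter stays in $N(H_j)$. So there is a constant $r_0$ such that
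\begin{equation}\label{eq:near}
d_X(x_i,N(H_j))\le r_0\qquad\text{whenever }j^-\le i\le j^+ .
\end{equation}
Define
\[
p_j=\min\{1,e^{\Phi_j-\Phi_{j^+}}\},\qquad q_j=\min\{1,e^{\Phi_{j^-}-\Phi_j}\},\qquad t_{kj}=p_kq_je^{\Phi_j-\Phi_k}.
\]
By (a), taking the minimum with $1$ changes these quantities by a bounded factor. Hence
\[
\log t_{kj}=\Phi_{j^-}-\Phi_{k^+}+O(1).
\]

We claim that, for $k<j$,
\begin{equation}\label{eq:twosided}
\log t_{kj}-O(1)\le\psi(H_k,H_j)\le\max\{0,\log t_{kj}\}+O(1).
\end{equation}
If $k^+\le j^-$, then \eqref{eq:near} gives $\psi(H_k,H_j)\le\psi(x_{k^+},x_{j^-})+O(1)=\log t_{kj}+O(1)$. If $k^+>j^-$, then the intervals $[k^-,k^+]$ and $[j^-,j^+]$ meet, and \eqref{eq:near} gives $\psi(H_k,H_j)\le O(1)$. This proves the upper bound.

For the lower bound, first suppose that $j^--k^+$ is less than a large constant. Then $\log t_{kj}\le O(1)$ by (a), and we use that $\psi$ is bounded below. Otherwise, take $x\in N(H_k)$ and $y\in N(H_j)$. Their nearest points on the geodesic are separated by the long segment from $x_{k^+}$ to $x_{j^-}$. So a geodesic from $x$ to $y$ passes within bounded distance of $x_{k^+}$ and then of $x_{j^-}$. It follows that
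\[
\psi(x,y)=\psi(x,x_{k^+})+\psi(x_{k^+},x_{j^-})+\psi(x_{j^-},y)+O(1)\ge\log t_{kj}-O(1).
\]
This proves \eqref{eq:twosided}.

For large $C$ we therefore have $C^{-1}t_{kj}\le e^{\psi(H_k,H_j)}\le C\max\{1,t_{kj}\}$. Put $\theta_{kj}=\min\{C,e^{\psi(H_k,H_j)}/t_{kj}\}$. Then either $e^{\psi(H_k,H_j)}=\theta_{kj}t_{kj}$, or $0<\theta_{kj}t_{kj}<e^{\psi(H_k,H_j)}\le C$. This gives (b).

Finally, let $n_0$ bound the number of hyperplanes $H$ with $N(H)$ within distance $r_0$ of a given vertex, and put $D=2n_0+1$. The hyperplanes $H_{i+1},\dots,H_{i+D}$ are distinct. By \eqref{eq:near}, at most $n_0$ of them have $j^-\le i$, and at most $n_0$ have $j^+\ge i+D$. So one of them has $j^+-j^-<D$. For this index, $\log(p_jq_j)=\Phi_{j^-}-\Phi_{j^+}+O(1)$ is bounded below. Enlarging $C$ gives (c).
\end{proof}

\section{Reflection representations attached to a potential}\label{sec:rep}

The construction depends on a small number $\delta>0$ and a large integer $R$, which will be chosen in Section~\ref{sec:cone}. For an ordered pair of hyperplanes, define
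\begin{equation}\label{eq:weights}
b(H,H')=\begin{cases}\lfloor\delta\,e^{\psi(H,H')}\rfloor&\text{if }d_X(H,H')\le R,\\0&\text{otherwise.}\end{cases}
\end{equation}
This function is $\Gamma$-invariant and bounded. We always assume that $\delta\le1/C$, and that $\delta$ is so small that $b(H,H')=0$ whenever $d_X(H,H')=0$. These two conditions do not involve $R$. Put $B=\max\{2,\sup b\}$, and choose $R'\ge R$ with
\begin{equation}\label{eq:Rprime}
CBe^{-R'/C}\le\delta .
\end{equation}

\subsection{Passing to a finite cover}

\begin{lemma}\label{cover}
There is a finite index normal subgroup $\Gamma_0<\Gamma$ with the following property. If $g\in\Gamma_0$, $d_X(H,H')\le R'$ and $d_X(H,gH')\le R'$, then $gH'=kH'$ for some $k\in\Stab(H)$.
\end{lemma}

\begin{proof}
There are finitely many $\Gamma$-orbits of pairs $(H,H')$ with $d_X(H,H')\le R'$. Since we ask for a normal subgroup, it suffices to treat one pair from each orbit and intersect the resulting subgroups.

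The action is proper and the stabilizers act cocompactly on $N(H)$ and $N(H')$. So the set of $g\in\Gamma$ with $d_X(H,gH')\le R'$ is a finite union of double cosets $\Stab(H)g_i\Stab(H')$. By Theorem~\ref{separable}, some finite index normal subgroup misses all of those that do not contain $1$. An element $g$ of this subgroup with $d_X(H,gH')\le R'$ then lies in $\Stab(H)\Stab(H')$.
\end{proof}

Let $I$ be the finite set of $\Gamma_0$-orbits of hyperplanes. The group $\Gamma$ acts on $I$. Taking $H'=H$ in Lemma~\ref{cover} shows that distinct hyperplanes at distance at most $R'$ lie in distinct orbits.

The lemma also shows that there is a well-defined $\Gamma$-invariant function $\bar b$ on $I\times I$ with
\[
\bar b([H],[H'])=b(H,H')\qquad\text{whenever }d_X(H,H')\le R',
\]
and $\bar b=0$ on pairs of orbits having no such representatives. It vanishes on the diagonal, and $0\le\bar b\le B$.

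\subsection{The representation}

Let $V=\R^I$, and write $v_H$ for the basis vector of the orbit $[H]$. Define a linear functional $\xi_H$ and a linear map $r_H$ by
\[
\xi_H(v_{H'})=\begin{cases}-2&\text{if }[H']=[H],\\ \bar b([H'],[H])&\text{otherwise,}\end{cases}
\qquad r_H(w)=w+\xi_H(w)\,v_H .
\]
Each $r_H$ is an involution in $\GL(\Z^I)$ which depends only on $[H]$. If $H$ and $H'$ cross, then $[H]\ne[H']$ and $\xi_H(v_{H'})=\xi_{H'}(v_H)=0$. So $r_H$ and $r_{H'}$ commute.

For an edge path from $x$ to $y$ which crosses $H_1,\dots,H_N$ in this order, put
\[
U(x,y)=r_{H_N}\cdots r_{H_1}.
\]
This product is unchanged by removing a backtrack or by pushing the path across a square. As $X$ is simply connected, it depends only on $x$ and $y$, and $U(y,z)U(x,y)=U(x,z)$.

Let $\Pi_g$ be the permutation matrix with $\Pi_gv_H=v_{gH}$. Invariance of $\bar b$ gives $\Pi_gU(x,y)\Pi_g^{-1}=U(gx,gy)$. Therefore
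\begin{equation}\label{eq:rho}
\rho(g)=U(go,o)\,\Pi_g
\end{equation}
defines a representation $\rho\colon\Gamma\to\GL(\Z^I)$. Indeed,
\[
\rho(g)\rho(k)=U(go,o)\,U(gko,go)\,\Pi_{gk}=\rho(gk).
\]

We give $V$ a multiple $\|\cdot\|$ of the standard Euclidean norm, so large that
\begin{equation}\label{eq:norm}
C\,|\xi_H(w)|\le\delta^2\|w\|\qquad\text{for all $H$ and all $w\in V$.}
\end{equation}
The matrices $\rho(g)$ and $U(go,o)$ have the same singular values.

\subsection{The recurrence along a geodesic}

Fix a geodesic $x_0,\dots,x_N$, with the notation of Lemma~\ref{factor}. Abbreviate $v_{H_j},\xi_{H_j},r_{H_j}$ to $v_j,\xi_j,r_j$. Given $w\in V$ and real numbers $u_1,\dots,u_N$, put
\begin{equation}\label{eq:W}
W_n=w+\sum_{k\le n}e^{\Phi_k}u_k\,v_k .
\end{equation}
The relation $W_j=r_jW_{j-1}$ says that $e^{\Phi_j}u_j=\xi_j(W_{j-1})$. Equivalently,
\begin{equation}\label{eq:rec}
u_j=e^{-\Phi_j}\xi_j(w)+\sum_{k<j}\beta_{kj}u_k,\qquad\text{where }\beta_{kj}=e^{\Phi_k-\Phi_j}\xi_j(v_k).
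\end{equation}
By Lemma~\ref{factor}(a) and \eqref{eq:norm}, the first term has absolute value at most $\delta^2\|w\|$.

\begin{lemma}\label{kernel}
Let $L=2C^2$ and $E_{kj}=\beta_{kj}-\delta\,\theta_{kj}p_kq_j$. For all $k<j$ we have
\[
|\beta_{kj}|\le L\delta\qquad\text{and}\qquad|E_{kj}|\le2L\delta .
\]
If $j-k\le R$, then also $|E_{kj}|\le Le^{-(j-k)/L}$.
\end{lemma}

\begin{proof}
Note that $d_X(H_k,H_j)\le j-k$. If $j-k\le R'$, then $[H_k]\ne[H_j]$ and $\xi_j(v_k)=b(H_k,H_j)$. Parts (a) and (b) of Lemma~\ref{factor} give
\[
0\le\beta_{kj}\le\delta\,e^{\psi(H_k,H_j)}e^{\Phi_k-\Phi_j}\le\delta(C+C^2)\le L\delta .
\]
If $j-k>R'$, then $|\beta_{kj}|\le CBe^{-R'/C}\le\delta$ by \eqref{eq:Rprime}. This proves the first bound, and the second follows from it.

If $j-k\le R$, then $\xi_j(v_k)=\lfloor\delta e^{\psi(H_k,H_j)}\rfloor$. By Lemma~\ref{factor}(b), this differs from $\delta\theta_{kj}p_kq_je^{\Phi_j-\Phi_k}$ by at most $1+C\delta\le2$. So $|E_{kj}|\le2e^{\Phi_k-\Phi_j}\le2Ce^{-(j-k)/C}$.
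\end{proof}

The constant $L$ depends only on $X$ and $\psi$. In particular it is independent of $\delta$, $R$ and $\Gamma_0$.

\section{The recurrence has a dominant solution}\label{sec:cone}

In this section we choose the parameters and estimate the singular values of $U(x,y)$. The method is the contraction of cones, which goes back to Birkhoff \cite{Bir57}.

\subsection{Choice of parameters}

Put
\[
a=\frac1{4L^3},\qquad K=\frac{8L}{a},\qquad M=2L^2K .
\]
Let $\tau\in(0,1/(2L)]$ be a small number depending only on $L$, to be fixed in Lemma~\ref{invariance}. For an integer $T\ge L$, set
\[
\delta=\tau/T,\qquad\eta=a\delta/4,\qquad\omega(\delta)=\sum_{i\ge1}\min\{2L\delta,\,Le^{-i/L}\}.
\]
By dominated convergence, $\omega(\delta)\to0$ as $T\to\infty$. So for every sufficiently large $T$, the number $\delta$ satisfies the conditions of Section~\ref{sec:rep}, and there is an integer $R>T$ with
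\begin{equation}\label{eq:params}
\delta\tau+\omega(\delta)+2L\tau e^{-\eta(R-T)}\le\tau^2 .
\end{equation}
Fix such $T$ and $R$, and carry out the construction of Section~\ref{sec:rep}. The order of choices is thus $L,\tau,T,R,R',\Gamma_0$, and $\delta$ can be made as small as we like.

Consider a geodesic whose length $N\ge2T$ is a multiple of $T$. A \emph{solution} is a vector $\bu=(w,u_1,\dots,u_N)\in V\times\R^N$ which satisfies \eqref{eq:rec} for $T<j\le N$. The entries $w,u_1,\dots,u_T$ are arbitrary and determine the others. By \eqref{eq:W}, every solution satisfies
\begin{equation}\label{eq:transport}
W_N(\bu)=U(x_T,x_N)\,W_T(\bu).
\end{equation}

Write $u^-=\max\{-u,0\}$. For $n\le N$, define
\begin{align*}
S_n(\bu)&=\sum_{k\le n}p_ku_k,&\|\bu\|_n&=e^{\eta n}\|w\|+\sum_{k\le n}e^{\eta(n-k)}|u_k|,\\
\nu_n(\bu)&=\sum_{k\le n}p_ku_k^-,&Q_n(\bu)&=\|\bu\|_n+M\nu_n(\bu).
\end{align*}
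The function $S_n$ is linear, with $|S_n|\le\|\cdot\|_n$. The function $Q_n$ is subadditive and positively homogeneous, with $\|\cdot\|_n\le Q_n\le(1+M)\|\cdot\|_n$. So the set of solutions
\[
\cK_n=\{\bu:Q_n(\bu)\le KS_n(\bu)\}
\]
is a convex cone on which $S_n\ge0$.

\subsection{The cones are strictly invariant}

We advance in blocks of length $T$. Let $T\le n\le N-T$. For $n<j\le n+T$, the main term of $u_j$ is
\[
\mu_j=\delta q_j\sum_{k\le n}\theta_{kj}p_ku_k .
\]
Sums over $j$ in the next two lemmas run over this block.

\begin{lemma}\label{remainder}
Every solution satisfies $\sum_j|u_j-\mu_j|\le3L^2\tau^2\|\bu\|_n$.
\end{lemma}

\begin{proof}
Let $\Sigma=\sum_j|u_j|$. By \eqref{eq:rec} and Lemma~\ref{kernel}, we have $|u_j|\le L\delta(\|\bu\|_n+\Sigma)$. Summing over the block and using $L\tau\le1/2$, we get $\Sigma\le2L\tau\|\bu\|_n$. Now write
\[
u_j-\mu_j=e^{-\Phi_j}\xi_j(w)+\sum_{k\le n}E_{kj}u_k+\sum_{n<k<j}\beta_{kj}u_k .
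\]
After summing absolute values over $j$, the first term contributes at most $\delta\tau\|\bu\|_n$. The third contributes at most $L\tau\Sigma\le2L^2\tau^2\|\bu\|_n$.

For the second term, fix $k\le n$. The indices $j$ with $j-k\le R$ contribute at most $\omega(\delta)|u_k|$, by Lemma~\ref{kernel}. The other indices contribute at most $2L\tau|u_k|$, and they occur only if $n-k>R-T$. So the second term contributes at most
\[
\big(\omega(\delta)+2L\tau e^{-\eta(R-T)}\big)\|\bu\|_n .
\]
The lemma follows from \eqref{eq:params}.
\end{proof}

\begin{lemma}\label{invariance}
If $\tau$ is small enough in terms of $L$, then every $\bu\in\cK_n$ satisfies
\[
Q_{n+T}\le(1-a\tau/4)\,KS_{n+T}\qquad\text{and}\qquad(1+a\tau/2)\,S_n\le S_{n+T}\le(1+3L\tau)\,S_n .
\]
In particular, $\cK_n\subset\cK_{n+T}$.
\end{lemma}

\begin{proof}
Implied constants in this proof depend only on $L$. Since $\bu\in\cK_n$, we have $\|\bu\|_n\le KS_n$ and $\nu_n\le S_n/(2L^2)$. The positive terms of $\sum_{k\le n}p_ku_k$ add up to $S_n+\nu_n$, and $\theta_{kj}\in[1/L,L]$. Hence
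\[
\frac{S_n}{2L}\le\frac{S_n+\nu_n}{L}-L\nu_n\le\sum_{k\le n}\theta_{kj}p_ku_k\le L(S_n+\nu_n)\le2LS_n .
\]
In particular, every $\mu_j$ is non-negative.

By Lemma~\ref{factor}(c), the block contains at least $T/(2L)$ indices with $p_jq_j\ge1/L$. Therefore
\[
\sum_jp_j\mu_j\ge a\tau S_n\qquad\text{and}\qquad\sum_j\mu_j\le2L\tau S_n=\frac{a\tau}4\,KS_n .
\]
Lemma~\ref{remainder} gives $\sum_j|u_j-\mu_j|=O(\tau^2)S_n$. It follows that
\[
\big(1+a\tau-O(\tau^2)\big)S_n\le S_{n+T}\le\big(1+2L\tau+O(\tau^2)\big)S_n .
\]

Since $\mu_j\ge0$, we have $u_j^-\le|u_j-\mu_j|$, and so $\nu_{n+T}\le\nu_n+O(\tau^2)S_n$. Also $\eta T=a\tau/4$, so
\[
\|\bu\|_{n+T}\le e^{a\tau/4}\Big(\|\bu\|_n+\frac{a\tau}4KS_n+O(\tau^2)S_n\Big).
\]
Adding these estimates and using $Q_n\le KS_n$, we obtain
\[
Q_{n+T}\le\big(1+a\tau/2+O(\tau^2)\big)KS_n .
\]
Finally, $(1-a\tau/4)(1+a\tau)=1+3a\tau/4+O(\tau^2)$. So all the stated inequalities hold for small $\tau$.
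\end{proof}

\subsection{Every solution is close to a multiple of one solution}

Choose $k_0\le T$ with $p_{k_0}\ge1/L$. Let $\bz$ be the solution with $w=0$, with $k_0$-th entry $1$, and with all its other entries of index at most $T$ equal to $0$. Then $Q_T(\bz)\le e^{a\tau/4}\le2$ and $KS_T(\bz)\ge8/a\ge4$. Thus
\begin{equation}\label{eq:inside}
Q_T(\bz)\le\tfrac12KS_T(\bz).
\end{equation}
By Lemma~\ref{invariance}, we have $\bz\in\cK_n$ for all positive multiples $n\le N$ of $T$, and
\begin{equation}\label{eq:growth}
1/L\le S_N(\bz)\le e^{3L\delta N}.
\end{equation}

\begin{lemma}\label{attract}
Put $A=1+M+K$ and $\kappa=a\tau/(8+4M)$. For every solution $\bu$ with $\|\bu\|_T\le1$ there is $s\in[-A,A]$ such that
\[
\|\bu-s\bz\|_N\le2AK(1-\kappa)^{N/T-1}S_N(\bz).
\]
\end{lemma}

\begin{proof}
We have $Q_T(\pm\bu)\le1+M$ and $|S_T(\bu)|\le1$. By \eqref{eq:inside} and $KS_T(\bz)\ge4$, both $\bu+A\bz$ and $A\bz-\bu$ lie in $\cK_T$.

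Suppose inductively that $\bx=\bu-s\bz$ and $\by=t\bz-\bu$ lie in $\cK_n$. In the rest of this paragraph, $Q$ and $S$ are evaluated at time $n+T$. Put
\[
\bx'=\bx-\kappa\,\frac{S(\bx)}{S(\bz)}\,\bz .
\]
Lemma~\ref{invariance} and the bound $Q(-\bz)\le(1+M)KS(\bz)$ give
\[
Q(\bx')\le\big(1-a\tau/4+\kappa(1+M)\big)KS(\bx)=(1-\kappa)KS(\bx)=KS(\bx').
\]
So $\bx'\in\cK_{n+T}$, and the same argument applies to $\by$. Thus the inductive hypothesis holds at time $n+T$ with
\[
s'=s+\kappa\,\frac{S(\bx)}{S(\bz)},\qquad t'=t-\kappa\,\frac{S(\by)}{S(\bz)}.
\]
Since $\bx+\by=(t-s)\bz$, we have $t'-s'=(1-\kappa)(t-s)$. Moreover $s\le s'\le t'\le t$.

At time $N$ we obtain $-A\le s\le t\le A$ with $t-s=2A(1-\kappa)^{N/T-1}$ and $\bx,\by\in\cK_N$. Then
\[
\|\bx\|_N\le KS_N(\bx)\le KS_N(\bx+\by)=K(t-s)S_N(\bz).\qedhere
\]
\end{proof}

\begin{proposition}\label{singular}
There are constants $C',c'>0$ such that, for all vertices $x$ and $y$ of $X$,
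\begin{gather*}
\psi(x,y)-C'\le\log\sigma_1(U(x,y))\le\psi(x,y)+3L\delta\,d_X(x,y)+C',\\
\sigma_2(U(x,y))\le C'e^{-c'd_X(x,y)}\,\sigma_1(U(x,y)).
\end{gather*}
\end{proposition}

\begin{proof}
Here $\lesssim$ and $\gtrsim$ denote inequalities up to constants that may depend on the whole construction, but not on $x$ and $y$. There are finitely many reflections. So adding or removing a bounded number of edges at the ends of a geodesic changes the singular values by bounded factors, and changes $\psi$ by a bounded amount. It therefore suffices to estimate $U=U(x_T,x_N)$ for a geodesic whose length $N\ge2T$ is a multiple of $T$. Put $Z=e^{\Phi_N}S_N(\bz)$.

By \eqref{eq:W} and Lemma~\ref{factor}(a), every solution satisfies
\begin{equation}\label{eq:upper}
\|W_N(\bu)\|\lesssim e^{\Phi_N}\|\bu\|_N .
\end{equation}
In particular $\|W_N(\bz)\|\lesssim Z$. Given $w\in V$ with $\|w\|\le1/2$, let $\bu$ be the solution with this $w$ and $u_1=\dots=u_T=0$. Then $\|\bu\|_T\le1$, and $W_N(\bu)=Uw$ by \eqref{eq:transport}. Lemma~\ref{attract} and \eqref{eq:upper} give $s\in[-A,A]$ with
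\[
\|Uw-sW_N(\bz)\|\lesssim(1-\kappa)^{N/T}Z .
\]
Thus $\sigma_1(U)\lesssim Z$. Moreover, $U$ maps the unit ball into a neighborhood of a line of radius $\lesssim(1-\kappa)^{N/T}Z$. So $\sigma_2(U)\lesssim(1-\kappa)^{N/T}Z$.

For the lower bound, Lemma~\ref{invariance} gives $S_N(\bz)-S_{N-T}(\bz)\gtrsim S_N(\bz)$. So for some $j$ with $N-T<j\le N$, the $j$-th entry $z_j$ of $\bz$ satisfies $z_j\gtrsim S_N(\bz)$. Since $j>T$, we have
\[
Z\lesssim e^{\Phi_j}z_j=\xi_j(W_{j-1}(\bz))\lesssim\|W_{j-1}(\bz)\|\lesssim\|W_N(\bz)\|.
\]
The last step holds because the two vectors differ by at most $T$ reflections. On the other hand, $W_T(\bz)=e^{\Phi_{k_0}}v_{k_0}$ has bounded norm. By \eqref{eq:transport}, we conclude that $\sigma_1(U)\gtrsim Z$. Together with \eqref{eq:growth}, this proves both estimates.
\end{proof}

\section{Anosov representations are dense}

\begin{repmain}
Let $\Gamma$ be a non-elementary cubulated hyperbolic group, let $\psi\in\Hpp$ and let $\eps>0$. There is a projective Anosov representation $\rho\colon\Gamma\to\SL_m(\Z)$ with $\ell_\psi\le\lambda_1\circ\rho\le(1+\eps)\ell_\psi$. If $\psi$ is symmetric, then $\rho$ can be chosen to preserve a non-degenerate integral quadratic form.
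\end{repmain}

\begin{proof}
Apply the construction to the reversed potential $\check\psi(x,y)=\psi(y,x)$, which is also proper. Let $\rho$ be the representation \eqref{eq:rho}. Since $g\mapsto go$ is a quasi-isometry, the second estimate of Proposition~\ref{singular} shows that $\rho$ is projective Anosov. The first estimate gives
\[
\psi(o,go)-C'\le\log\sigma_1(\rho(g))\le\psi(o,go)+3L\delta\,d_X(o,go)+C'.
\]
By Lemma~\ref{basic}(3), we have $d_X(o,go)\le c^{-1}\psi(o,go)+O(1)$, where $c>0$ depends only on $X$ and $\psi$. Replace $g$ by $g^n$, divide by $n$ and let $n\to\infty$. This yields
\[
\ell_\psi(g)\le\lambda_1(\rho(g))\le(1+3L\delta/c)\,\ell_\psi(g).
\]
It remains to choose $T$ so large that $3L\delta/c\le\eps$.

Now suppose that $\psi$ is symmetric. Then so is $\bar b$, and $\langle v_H,v_{H'}\rangle=\xi_H(v_{H'})$ defines an integral symmetric bilinear form on $V$. The map $r_H$ is the orthogonal reflection in the vector $v_H$, which has square $-2$. The matrices $\Pi_g$ also preserve the form, and hence so does $\rho$.

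The radical $V_0$ of the form is a rational subspace, fixed pointwise by every $r_H$. So $\rho(g)$ acts on $V_0$ as $\Pi_g$, which has finite order. The representation on $V/V_0$ preserves a lattice and a non-degenerate integral form. Passing to it removes only eigenvalues of modulus $1$. For $g$ of infinite order, this leaves $\lambda_1$ unchanged and does not increase $\lambda_2$. By Theorem~\ref{KP} the quotient is still projective Anosov, and we replace $\rho$ by it.

In either case $\det\rho=\pm1$, and $\rho\oplus\det\rho$ takes values in some $\SL_m(\Z)$. It has the same $\lambda_1$, and its second exponent is $\max\{\lambda_2\circ\rho,0\}$. So it is projective Anosov by Theorem~\ref{KP}. In the symmetric case, we extend the quadratic form by the square of the new coordinate.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dense}]
Let $\rho$ be given by Theorem~\ref{main}. The inequalities between the lengths imply that
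\[
h(\psi)/(1+\eps)\le h(\psi_\rho)\le h(\psi).
\]
By \eqref{eq:d}, both $d(\psi,\psi_\rho)$ and $d(\psi_\rho,\psi)$ are at most $\log(1+\eps)$. If $\psi\in D_\Gamma$, we choose $\rho$ preserving a non-degenerate quadratic form. The class of $\psi_\rho$ then lies in $\cD$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{roots}]
We construct projective Anosov representations $\rho_0,\dots,\rho_k$ one at a time. Write $\Lambda_i=\lambda_1\circ\rho_i$ and $G_i=(\lambda_1-\lambda_2)\circ\rho_i$. Each of these functions is bounded below by a positive multiple of $|\cdot|_\infty$.

Let $\rho_0$ be given by Theorem~\ref{main} for $\psi_0$. Having chosen $\rho_0,\dots,\rho_{i-1}$, take $t_i>0$ so small that
\[
2k\,t_i\ell_{\psi_i}\le\min\{\Lambda_{i-1},G_0,\dots,G_{i-1}\}.
\]
Then $\phi=\psi_{\rho_{i-1}}-t_i\psi_i$ is a proper potential with $\ell_\phi=\Lambda_{i-1}-t_i\ell_{\psi_i}$. Since $\ell_\phi$ and $\ell_{\psi_i}$ are comparable, Theorem~\ref{main} gives $\rho_i$ with $\ell_\phi\le\Lambda_i\le\ell_\phi+\eps t_i\ell_{\psi_i}$. That is,
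\[
(1-\eps)\,t_i\ell_{\psi_i}\le\Lambda_{i-1}-\Lambda_i\le t_i\ell_{\psi_i}.
\]

For $j\le k$ we get $\Lambda_j-\Lambda_k\le G_j/2$, and so $\lambda_2\circ\rho_j\le\Lambda_k$. The $k+1$ largest exponents of $\rho=\rho_0\oplus\dots\oplus\rho_k$ are therefore $\Lambda_0\ge\dots\ge\Lambda_k$. This gives the stated inequalities, and Theorem~\ref{KP} gives the Anosov properties.
\end{proof}

\section{Examples of approximated geometric structures}

\subsection{Hilbert geometries}

We use a theorem of Danciger, Gu\'eritaud and Kassel \cite{DGK24}; see also Zimmer \cite{Zim21}. If a projective Anosov subgroup of $\mathsf{PGL}_m(\R)$ preserves a non-empty properly convex open subset of projective space, then it acts convex cocompactly on some strictly convex open set $\Omega$. The translation length of an element in the Hilbert metric of $\Omega$ is $\frac12(\lambda_1-\lambda_m)$.

\begin{proposition}\label{hilbert}
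Let $\Gamma$ be a torsion-free non-elementary cubulated hyperbolic group, let $\psi\in D_\Gamma$ and let $\eps>0$. Then $\Gamma$ acts convex cocompactly on a strictly convex domain, by integral projective transformations, with Hilbert translation lengths between $\ell_\psi$ and $(1+\eps)\ell_\psi$.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{main} to $\psi/2$, and take the symmetric square of the resulting representation $\rho$. It is projective Anosov and preserves the cone of positive definite symmetric tensors. Its projectivization is discrete and has finite kernel, so it is faithful. The theorem quoted above provides the domain. The translation length of $g$ is $\lambda_1(\rho(g))+\lambda_1(\rho(g^{-1}))$, and $\ell_\psi(g^{-1})=\ell_\psi(g)$.
\end{proof}

\subsection{Geodesic flows}

\begin{proof}[Proof of Corollary~\ref{manifolds}]
In dimensions two and three, $Y$ carries a hyperbolic metric, by uniformization and geometrization. Its fundamental group is then cubulated; see \cite{KM12,BW12} for dimension three. Part (1) is Proposition~\ref{hilbert} for the orbit pseudo-metric of the action on the universal cover $\widetilde Y$.

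For part (2), choose a smooth function $f_1$ with $f<f_1\le f+\eps/2$. For $x,y\in\widetilde Y$, let $\psi(x,y)$ be the integral of $f_1$ along the oriented geodesic from $x$ to $y$. Moving an endpoint a distance $r$ changes this integral by $O(r+1)$ \cite[Lemma~3.2]{PPS15}. It is exactly additive along geodesics.

In a hyperbolic space, the distance from $z$ to the geodesic $[x,y]$ is the Gromov product at $z$, up to a bounded error. So the restriction of $\psi$ to an orbit satisfies \eqref{eq:pot}. Its stable length is $g\mapsto\int_{c_g}f_1$, and it is proper because $\min f_1>0$. Now apply Theorem~\ref{main} with error $\eps/(2\max f_1)$.
\end{proof}

Distinct primitive oriented closed geodesics are disjoint in $T^1Y$. So part (2) allows us to prescribe $\lambda_1$ on any finite set of them, independently and to any accuracy. This also shows that the dimension cannot be bounded in Theorem~\ref{main}. In $\SL_m(\R)$ one always has $\lambda_1(\rho(g^{-1}))\le(m-1)\lambda_1(\rho(g))$, while a potential can make the ratio of these two lengths arbitrarily large.

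\section{Further questions}

Corollary~\ref{dense} and Remark~\ref{superrigid} describe two extremes. Our proof uses hyperplanes in an essential way, and it says nothing about the groups in between.

\begin{question}
If $\cA$ is dense in $\cH$, must $\Gamma$ be cubulated? What is the closure of $\cA$ when $\Gamma$ is a uniform lattice in $\mathsf{PU}(n,1)$ with $n\ge2$?
\end{question}

We have not determined the Zariski closures of our representations, and those in Theorem~\ref{roots} are reducible.

\begin{question}
Do Theorems~\ref{main} and~\ref{roots} hold with $\rho(\Gamma)$ Zariski dense in $\SL_m(\R)$, if one drops the requirement of an invariant form?
\end{question}

The dimension $m$ comes from Theorem~\ref{separable}, and we give no bound on it.

\begin{question}
For a fixed metric structure, such as a variable curvature metric on a surface, how fast must $m$ grow as $\eps\to0$?
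\end{question}

\end{document}
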